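\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\numberwithin{equation}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Kk}{{\mathcal K}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
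\newcommand{\supp}{\operatorname{supp}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\RS}{\operatorname{RS}}

\begin{document}

\title[Non-squeezing for reductions]{Filtered homology and non-squeezing
for reductions of symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the reduction of a symplectic homeomorphism along a
coisotropic submanifold of any codimension obeys Gromov's non-squeezing
theorem. This confirms a conjecture of Buhovsky and Opshtein. The
homeomorphism is only required to be a uniform limit of symplectic
embeddings locally. It follows that there is a normalized capacity
preserved by all reductions, and that a reduction between surfaces is
itself a symplectic homeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $h\colon W\to W'$ between symplectic manifolds is called
\emph{symplectic} if, near every point, it is a uniform limit of
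symplectic embeddings. Suppose that $h$ takes a coisotropic submanifold
$C$ onto a smooth submanifold $C'$. Then $C'$ is coisotropic and $h$
matches the two characteristic foliations, \cite{hls1}. Hence $h$ carries
each transversal $T$ of the first foliation to a transversal of the
second. Transversals are symplectic manifolds, and the homeomorphism
$T\to h(T)$ is called a \emph{reduction} of $h$; see Section
\ref{sec:example}. The embeddings which approximate $h$ need not respect
$C$, so they provide no symplectic approximations of the reduction. In
this paper we show that reductions nevertheless satisfy the non-squeezing
theorem.

Let $c(H)$ be Viterbo's spectral invariant, \cite{vi1}, of a compactly
supported Hamiltonian $H$ on $\R^{2m}$, $m\geq 1$. It extends by
continuity to continuous functions. Our main calculation concerns the
class of \emph{reduced homeomorphisms} (Definition \ref{def:reduced}),
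which contains all reductions.

\begin{Theorem}
\label{thm:spectral}
Let $g\colon X\to U$ be a reduced homeomorphism from a symplectic manifold
$X$ onto an open subset $U\subset\R^{2m}$. Let $F\geq 0$ be a smooth,
compactly supported function on $X$ with no critical values in
$(0,\max F)$ and no non-constant periodic orbits of period at most one.
Then
$$
c(F\circ g^{-1})=\max F .
$$
\end{Theorem}

Write $B_r\subset\R^{2m}$ for the open ball of radius $r$ and
$Z_R=B^2_R\times\R^{2m-2}$ for the open symplectic cylinder of radius $R$.
Theorem \ref{thm:spectral} leads to the following extension of Gromov's
theorem, \cite{gr}, which is Conjecture 1 of Buhovsky and Opshtein,
\cite{bo}.

\begin{Theorem}
\label{thm:main}
Let $h$ be a symplectic homeomorphism taking a coisotropic submanifold $C$
onto a smooth submanifold, and let $T\subset C$ be a transversal
symplectomorphic to $B_r$. If $h(T)$ embeds symplectically into $Z_R$,
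then $r\leq R$.
\end{Theorem}

Humili\`ere, Leclercq and Seyfaddini asked in \cite{hls2} whether
reductions preserve a symplectic capacity and whether they are symplectic
homeomorphisms. We answer the first question in general and the second one
for two-dimensional transversals.

\begin{Corollary}
\label{cor:capacity}
~
\begin{enumerate}
\item[(i)] There is a normalized symplectic capacity $w$ such that
$w(g(Y))=w(Y)$ for every reduction $g\colon T\to T'$ and every open set
$Y\subset T$.
\item[(ii)] A reduction which is a diffeomorphism is a symplectomorphism.
\item[(iii)] A reduction between surfaces is a symplectic homeomorphism.
\end{enumerate}
\end{Corollary}

These results were known in special cases. Theorem \ref{thm:main} is
proved in \cite{bo} when $C$ is a hypersurface and $h$ is a global limit
of symplectic embeddings; the argument rests on a rigidity theorem for
symplectic submanifolds of codimension two. In \cite{hls2}, reductions are
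shown to preserve spectral invariants when $W$ is a standard torus and $C$
is a standard subtorus, so that the leaves are compact. Related
non-squeezing results for coisotropic cylinders and globally defined
Hamiltonian maps of Euclidean space are obtained in \cite{bu}. Assertion
(ii) is proved in \cite{bo} under the stronger assumption that $h|_C$ is a
diffeomorphism. Here there is no condition on $W$, on the codimension of
$C$ or on its leaves, and $h$ need only be defined near $T$.

The scheme of the proof resembles that of Cieliebak, Ginzburg and Kerman,
\cite{cgk}, who used theirs, building on \cite{fhw}, to find closed
characteristics near symplectic submanifolds. They calculate filtered
homology in two ways. Squeezing a domain between two standard ones shows
that a distinguished class is born within a definite range of actions. On
the other hand, a shell without closed characteristics cannot give birth
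to any class. We make a similar comparison for the image of a shell under
$g$. The squeezing step uses only inclusions and is insensitive to the
roughness of $g$ (Lemma \ref{lem:squeeze}). The second step needs a new
proof, since the Hamiltonian $F\circ g^{-1}$ is merely continuous and the
orbits of its flow have no well-defined actions.

For this step we use sheaves. The quantization of continuous Hamiltonians
is due to Asano and Ike, \cite{ai2}, and the control of microsupports
under limits to Guillermou and Viterbo, \cite{gv}; see also
\cite{aghiv,gu,vi2}. The idea of testing a coisotropic submanifold with
continuous Hamiltonians which are constant on its leaves comes from
\cite{hls1,hls2}. What we add is a propagation theorem for reductions
(Proposition \ref{prop:propagation}) and an argument which recovers the
missing actions (Section \ref{sec:proof-spectral}).

\begin{Remark}
The case $C=W$ of Theorem \ref{thm:main} says that non-squeezing holds for
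homeomorphisms which are limits of symplectic embeddings only locally. For
global limits this follows at once from Gromov's theorem, but it is not
clear that the two notions agree; cf.\ \cite{cz}.
\end{Remark}

Section \ref{sec:reduced} introduces reduced homeomorphisms and shows that
reductions belong to this class. In Section \ref{sec:sheaves} we collect
the facts about sheaves and spectral invariants that we need, and prove
the propagation theorem. Theorems \ref{thm:spectral} and \ref{thm:main}
are proved in Section \ref{sec:proofs}. The capacity $w$ is constructed in
Section \ref{sec:capacity}, where we also prove Corollary
\ref{cor:capacity}.

\section{Reduced homeomorphisms}
\label{sec:reduced}

\subsection{Definition of reduced homeomorphisms}
We denote by $(q,p)$ the standard coordinates on $T^*\R^k$ or $T^*\T^k$,
and by $\pi$ the projection of a product $X\times T^*\R^k$ or
$X\times T^*\T^k$ to $X$.

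\begin{Definition}
\label{def:reduced}
A homeomorphism $g\colon X\to X'$ between symplectic manifolds is
\emph{reduced} if for every $x\in X$ there are an integer $k\geq 0$, an
open neighborhood $O$ of $(x,0,0)$ in $X\times T^*\R^k$ and a continuous
injection $h\colon O\to X'\times T^*\R^k$ with the following properties.
\begin{enumerate}
\item[RH1.] The map $h$ is the uniform limit of a sequence of symplectic
embeddings $\psi_j\colon O\to X'\times T^*\R^k$.
\item[RH2.] We have $h^{-1}(\{p=0\})=O\cap\{p=0\}$, and
$\pi\circ h=g\circ\pi$ on this set.
\end{enumerate}
We call $h$ a \emph{lift} of $g$ at $x$.
\end{Definition}

By invariance of domain, $h(O)$ is open. A standard degree argument (see,
e.g., \cite[Section 1]{bo}) shows that every compact subset of $h(O)$ lies
in $\psi_j(O)$ for large $j$, and that $\psi_j^{-1}\to h^{-1}$ uniformly
on it. Consequently, for a continuous function $\theta$ with compact
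support in $O$,
\begin{equation}
\label{eq:uniform}
\theta\circ\psi_j^{-1}\to\theta\circ h^{-1}\quad\text{uniformly},
\end{equation}
where all these functions are extended by zero.

\begin{Lemma}
\label{lem:pseudogroup}
Symplectic homeomorphisms are reduced. The class of reduced homeomorphisms
is closed under restriction to open sets, inversion, composition, and
taking the product with the identity map of a symplectic manifold.
\end{Lemma}

\begin{proof}
For the first assertion take $k=0$. Restrictions and products are clear.
After a translation in $q$, we may assume that a lift at $x$ sends
$(x,0,0)$ to $(g(x),0,0)$. Its inverse, restricted to a small
neighborhood, is then a lift of $g^{-1}$. Multiplying a lift by the
identity of $T^*\R$ raises $k$ by one. Hence two composable maps have
lifts with the same $k$, and these can be composed after their domains are
shrunk.
\end{proof}

\subsection{Example: reduction along a coisotropic submanifold}
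\label{sec:example}
Let $C$ be a coisotropic submanifold of codimension $k$ in a symplectic
manifold $W$ of dimension $2m+2k$. Near each point of $C$ there are
symplectic coordinates in which $W=\R^{2m}\times T^*\R^k$ and
$C=\{p=0\}$. The leaves of the characteristic foliation are then the
fibers of $\pi|_C$.

A \emph{transversal} is a topological submanifold $T\subset C$ such that,
in these coordinates, $\pi|_T$ is a local homeomorphism to $\R^{2m}$. The
maps $\pi|_T$ form an atlas with smooth symplectic transition maps. Thus
$T$ is a smooth symplectic manifold, even when it is not smoothly embedded
in $W$.

We rely on the following theorem from \cite{hls1}: \emph{if a symplectic
homeomorphism takes a coisotropic submanifold onto a smooth submanifold,
then the image is coisotropic and characteristic leaves go to
characteristic leaves.} The submanifolds need not be closed.

\begin{Proposition}
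\label{prop:reduction}
Let $h$ be a symplectic homeomorphism taking $C$ onto a smooth submanifold
$C'$, and let $T\subset C$ be a transversal. Then $h(T)$ is a transversal
in $C'$, and $h|_T\colon T\to h(T)$ is a reduced homeomorphism.
\end{Proposition}

\begin{proof}
Choose coordinates as above centered at $x\in T$ and at $h(x)$. Let $O$ be
a product neighborhood of $x$, so small that $h|_O$ is a uniform limit of
symplectic embeddings. The theorem just quoted, applied to $h|_O$, shows
that $\pi\circ h=g_0\circ\pi$ on $O\cap\{p=0\}$ for some continuous map
$g_0$. Applying it to $h^{-1}$, we see that $g_0$ is a homeomorphism near
the origin. Hence $h(T)$ is a transversal, $g_0$ represents $h|_T$ in the
charts given by $\pi$, and $h$ is a lift of $g_0$.
\end{proof}

\section{Sheaves and filtered homology}
\label{sec:sheaves}

\subsection{The Tamarkin category}
The material of this and the next subsection is known, and we only give
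statements and references.

We work in the unbounded derived category of sheaves over $\F=\Z_2$. The
constant sheaf on a locally closed set $A$, extended by zero, is denoted
by $\F_A$, and $\MS(\Ff)$ is the microsupport of $\Ff$. We use the
standard estimates for the microsupport of direct images, inverse images
and tensor products, \cite[Sections 5.4 and 6.4]{ks}; for unbounded
complexes see \cite{rs,gu}. We also need the microlocal Morse lemma on the
line. If $\Ee$ lives on an open interval and $a<b$ are points of this
interval, then
\begin{equation}
\label{eq:morse}
\begin{aligned}
\MS(\Ee)\subset\{\tau\geq 0\}&\ \Longrightarrow\ H^*_c([a,b);\Ee)=0,\\
\MS(\Ee)\subset\{\tau\leq 0\}&\ \Longrightarrow\ H^*_c((a,b];\Ee)=0,
\end{aligned}
\end{equation}
where $\tau$ is the fiber coordinate.

\subsubsection{The interleaving distance}
Let $N$ be a closed manifold, and write the points of $T^*(N\times\R)$ as
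$(x,a;\xi,\tau)$. The Tamarkin category $\Tt(N)$, \cite{ta}, consists of
the complexes $\Ff$ on $N\times\R$ such that
$H^*_c(\{x\}\times(-\infty,a);\Ff)=0$ for all $x$ and $a$. Its objects
satisfy $\MS(\Ff)\subset\{\tau\geq 0\}$. The \emph{reduced microsupport}
of $\Ff$ is
$$
\RS(\Ff)=\overline{\{(x,\xi/\tau)\mid (x,a;\xi,\tau)\in\MS(\Ff),\
\tau>0\}}\subset T^*N .
$$
For instance, the reduced microsupport of $\Oo_N=\F_{N\times[0,\infty)}$
is the zero section.

Let $T_\eps$ be the direct image under the translation $a\mapsto a+\eps$.
For $\eps\geq 0$ there is a canonical morphism $\Ff\to T_\eps\Ff$. An
\emph{$\eps$-interleaving} of $\Ff$ and $\Gg$ is a pair of morphisms
$\Ff\to T_\eps\Gg$ and $\Gg\to T_\eps\Ff$ whose two compositions are the
canonical morphisms for $2\eps$. The infimum of such $\eps$ is a
pseudo-distance $d(\Ff,\Gg)\in[0,\infty]$. Inverse and direct images under
maps of closed manifolds do not increase $d$. We write $\Ff\sim\Gg$ when
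$d(\Ff,\Gg)=0$.

\begin{enumerate}
\item[(T1)] Every Cauchy sequence in $\Tt(N)$ has a limit,
\cite{ai2,gv}. If $d(\Ff_j,\Ff)\to 0$, then every point of $\MS(\Ff)$ is
the limit of a sequence of points of the sets $\MS(\Ff_j)$, \cite{gv}.
\end{enumerate}
The last statement then holds for $\RS$ as well. In particular, objects at
distance zero have the same microsupport.

\subsubsection{Hamiltonian flows}
Let $H$ be a smooth, compactly supported function on $T^*N$. Its flow
$\varphi^s_H$ is given by $\dot x=\partial_\xi H$,
$\dot\xi=-\partial_xH$. Set $\hat H=\tau H(x,\xi/\tau)$ for $\tau\neq 0$
and $\hat H=0$ for $\tau=0$. This function is smooth off the zero section
of $T^*(N\times\R)$, and its flow covers $\varphi_H^s$. Let $J$ be an open
interval containing $0$, and let $(s,\varsigma)$ be the coordinates on
$T^*J$.

\begin{enumerate}
\item[(T2)] For each $\Ff\in\Tt(N)$ there is a complex $\Ll$ on
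$N\times\R\times J$, unique up to isomorphism, with $\Ll|_{s=0}\cong\Ff$
and $\MS(\Ll)\subset\{\varsigma=-\hat H\}$. The non-zero covectors in
$\MS(\Ll)$ are the points $(\varphi^s_{\hat H}(y);s,-\hat H(y))$, where
$y$ is a non-zero covector in $\MS(\Ff)$. The restrictions
$\Psi_H^s\Ff=\Ll|_s$ satisfy
$\Psi_H^{s+s'}\Ff\cong\Psi_H^s\Psi_H^{s'}\Ff$ and
$\RS(\Psi_H^s\Ff)=\varphi_H^s(\RS(\Ff))$. See \cite[Theorem 3.7 and
Proposition 3.12]{gks} and \cite{gu}.

\item[(T3)] Each $\Psi^s_H$ is an isometry of $\Tt(N)$, and there is a
universal constant $C_0$ such that
$d(\Psi^s_H\Ff,\Psi^s_K\Ff)\leq C_0|s|\sup|H-K|$; see \cite{ai1,ai2}.
\end{enumerate}
We call $\Ll$ the \emph{solution} for $H$ with initial value $\Ff$.

\subsection{Filtered homology and the spectral invariant}
\label{sec:spectral}
Let $\Ee\in\Tt(\mathrm{point})$. By \eqref{eq:morse}, for $a\leq b$ the
cohomology of $\Ee$ on $[a,b]$ equals that of the stalk $\Ee_b$.
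Restriction to $a$ therefore gives \emph{structure maps}
$H^*(\Ee_b)\to H^*(\Ee_a)$, which are also the maps induced by the
canonical morphisms. The complex of global sections of $\Ee$ is the
homotopy limit of the stalks as $a\to\infty$. Hence an interleaving
induces an isomorphism on $H^*(\R;\cdot)$. When $H^{2m}(\R;\Ee)=\F$, we
put
$$
c(\Ee)=\inf\{a\mid H^{2m}(\R;\Ee)\to H^{2m}(\Ee_a)\text{ is non-zero}\}.
$$
This number is $1$-Lipschitz with respect to $d$.

Following \cite{vi1}, identify $\R^{2m}\times\overline{\R^{2m}}$, with
coordinates $(z,z')$, with $T^*\R^{2m}\subset T^*S^{2m}$ by a linear
symplectomorphism which takes the diagonal to the zero section. Let $H$ be
a smooth, compactly supported function on $\R^{2m}$, and let $\chi$ be a
cut-off function equal to one near $\supp H$. The time-one flow of
$\chi(z')H(z)$ takes the zero section to the compactified graph of
$\varphi^1_H$. Denote by $\Ee_H\in\Tt(\mathrm{point})$ the direct image of
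$\Psi^1_{\chi(z')H(z)}\Oo_{S^{2m}}$.

The graph has a generating function $S$ quadratic at infinity. Up to a
shift of degree, $H^*((\Ee_H)_a)$ is the cohomology of the sublevel set
$\{S\leq a\}$ relative to a very low sublevel set; see \cite{vic,gv}. Thus
$H^*(\R;\Ee_H)=H^*(S^{2m})$, and $c(H)=c(\Ee_H)$ is Viterbo's invariant.
The following properties are classical, \cite{vi1}.

\begin{enumerate}
\item[(V1)] The restriction $H^*(\R;\Ee_H)\to H^*((\Ee_H)_a)$ is an
isomorphism when $a$ exceeds the actions of all one-periodic orbits of
$H$. A constant orbit $z$ has action $H(z)$.
\item[(V2)] We have $c(0)=0$ and $|c(H)-c(K)|\leq\sup|H-K|$. If $H\leq K$,
then $c(H)\leq c(K)$.
\item[(V3)] If $H\geq 0$ and $H\not\equiv 0$, then $c(H)>0$. If
$\supp H\subset Z_R$, then $c(H)\leq\pi R^2$.
\end{enumerate}

By (V2), the invariant $c$ extends to continuous functions with compact
support, and (V2) remains valid for them. The next lemma is the squeezing
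half of our argument.

\begin{Lemma}
\label{lem:squeeze}
Let $G\geq 0$ be a continuous function with compact support and
$G\not\equiv 0$. Then $c(G)>0$. If $\supp G\subset Z_R$, then
$c(G)\leq\pi R^2$.
\end{Lemma}

\begin{proof}
We have $H_-\leq G\leq H_+$, where $H_-$ is a smooth bump function
supported in a small ball and $H_+$ is smooth with support close to
$\supp G$. Now apply (V2) and (V3).
\end{proof}

\subsection{Propagation along reduced flows}
Let $G$ be a continuous, compactly supported function on $T^*N$, and let
$H_j$ be smooth, compactly supported functions converging uniformly to
$G$. By (T3) and (T1), the sequence $\Psi^s_{H_j}\Ff$ has a limit
$\Psi_G^s\Ff$. Up to $\sim$, the limit does not depend on any choices, and
so its microsupport is well defined. Since the maps $\Psi^s_{H_j}$ are
isometries,
\begin{equation}
\label{eq:group}
\Psi_G^{s+s'}\Ff\sim\Psi_G^s\Psi_G^{s'}\Ff .
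\end{equation}

Let $\pr\colon N\times\T^k\to N$ be the projection. Then
\begin{equation}
\label{eq:pullback}
\RS(\pr^{-1}\Ff)=\RS(\Ff)\times\{p=0\}\subset T^*N\times T^*\T^k .
\end{equation}
The evolution of such a pull-back depends only on the values of the
Hamiltonian on $\{p=0\}$. Fix a cut-off function $b(p)$ with $b(0)=1$.

\begin{Lemma}
\label{lem:stabilize}
Let $\tilde G$ be a continuous, compactly supported function on
$T^*N\times T^*\T^k$ which equals $G\circ\pi$ on $\{p=0\}$. Then
$\Psi^s_{\tilde G}\pr^{-1}\Ff\sim\pr^{-1}\Psi^s_G\Ff$.
\end{Lemma}

\begin{proof}
Choose smooth approximations $H_j\to G$ and $K_j\to\tilde G$, and set
$$
\tilde H_j=K_j+b(p)\big(H_j\circ\pi-K_j|_{p=0}\big).
$$
Then $\tilde H_j\to\tilde G$ uniformly, and $\tilde H_j=H_j\circ\pi$ on
$\{p=0\}$. Let $\Ll$ be the solution for $H_j$ with initial value $\Ff$.
The microsupport of $\pr^{-1}\Ll$ is contained in $\{p=0\}$. By the
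uniqueness in (T2), $\pr^{-1}\Ll$ is therefore the solution for
$\tilde H_j$ with initial value $\pr^{-1}\Ff$. Thus
$\Psi^s_{\tilde H_j}\pr^{-1}\Ff\cong\pr^{-1}\Psi^s_{H_j}\Ff$, and we let
$j\to\infty$.
\end{proof}

The following result is the only place where the lifts of a reduced
homeomorphism are used analytically.

\begin{Proposition}
\label{prop:propagation}
Let $g\colon X\to U$ be a reduced homeomorphism onto an open subset of
$T^*N$, and let $F$ be a smooth, compactly supported function on $X$. Set
$G=F\circ g^{-1}$ and $f^s=g\circ\varphi^s_F\circ g^{-1}$, extended to
$T^*N$ by zero and by the identity, respectively. Then
$$
\RS(\Psi^s_G\Ff)\subset f^s(\RS(\Ff))
$$
for all $\Ff\in\Tt(N)$ and $s\geq 0$.
\end{Proposition}

\begin{proof}
We have to show that
\begin{equation}
\label{eq:backward}
y\in\RS(\Psi^s_G\Ff)\ \Longrightarrow\ f^{-s}(y)\in\RS(\Ff).
\end{equation}
If $y\notin\supp G$, choose approximations $H_j$ of $G$ which all vanish
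on a fixed neighborhood of $y$. Then \eqref{eq:backward} follows from (T1)
and (T2), since $f^{-s}(y)=y$.

Next we prove that every $y_0\in U$ has a neighborhood on which
\eqref{eq:backward} holds for all $\Ff$ and all $s\in[0,s_0]$, where
$s_0>0$ does not depend on $\Ff$. This suffices. Indeed, $\supp G$ is
compact, so that a single $s_0$ works for all $y$, and \eqref{eq:group}
then extends the inclusion to all $s\geq 0$.

Let $h=\lim\psi_j$ be a lift of $g$ at $x_0=g^{-1}(y_0)$, with domain $O$.
After shrinking $O$, we may regard $h$ and the $\psi_j$ as embeddings into
$T^*N\times T^*\T^k$. Choose open neighborhoods $O_1\Subset O_2\Subset O$
of $(x_0,0,0)$ and a smooth function $\theta$, compactly supported in $O$
and equal to one on $O_2$. The flow of $F\circ\pi$ is
$\Phi^s=\varphi_F^s\times\id$. Pick $s_0>0$ such that
$\Phi^{-s}(O_1)\subset O_2$ for $0\leq s\leq s_0$. With $H_j\to G$ smooth,
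define
\begin{align*}
\tilde G&=\big(\theta\cdot(F\circ\pi)\big)\circ h^{-1}
 +(1-\theta\circ h^{-1})\,b(p)\,(G\circ\pi),\\
\tilde H_j&=\big(\theta\cdot(F\circ\pi)\big)\circ\psi_j^{-1}
 +(1-\theta\circ\psi_j^{-1})\,b(p)\,(H_j\circ\pi).
\end{align*}
By RH2, $\tilde G=G\circ\pi$ on $\{p=0\}$. The functions $\tilde H_j$ are
smooth and compactly supported, and they converge uniformly to $\tilde G$
by \eqref{eq:uniform}. On $\psi_j(O_2)$ we have
$\tilde H_j=F\circ\pi\circ\psi_j^{-1}$. Therefore
\begin{equation}
\label{eq:conjugate}
\varphi^{-s}_{\tilde H_j}\circ\psi_j=\psi_j\circ\Phi^{-s}
\quad\text{on $O_1$, for $0\leq s\leq s_0$.}
\end{equation}

Now let $y=g(x)$, where $\tilde x=(x,0,0)\in O_1$, and assume that
$y\in\RS(\Psi_G^s\Ff)$ with $s\in[0,s_0]$. By RH2, \eqref{eq:pullback} and
Lemma \ref{lem:stabilize},
$$
h(\tilde x)\in\RS(\pr^{-1}\Psi^s_G\Ff)
=\RS(\Psi^s_{\tilde G}\pr^{-1}\Ff).
$$
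According to (T1) and (T2), $h(\tilde x)$ is a limit of points
$$
\tilde y_j\in\varphi^s_{\tilde H_j}\big(\RS(\Ff)\times\{p=0\}\big).
$$
For large $j$ we can write $\tilde y_j=\psi_j(\tilde x_j)$ with
$\tilde x_j\in O_1$ and $\tilde x_j\to\tilde x$. By \eqref{eq:conjugate},
the points $\psi_j(\Phi^{-s}(\tilde x_j))$ lie in the closed set
$\RS(\Ff)\times\{p=0\}$. Hence so does their limit
$h(\varphi_F^{-s}(x),0,0)$. Applying $\pi$ and using RH2 once more, we
obtain $f^{-s}(y)=g(\varphi_F^{-s}(x))\in\RS(\Ff)$.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

We first deduce non-squeezing from Theorem \ref{thm:spectral}. By
Proposition \ref{prop:reduction} and Lemma \ref{lem:pseudogroup}, Theorem
\ref{thm:main} is a special case of the following statement.

\begin{Theorem}
\label{thm:nonsqueezing}
If there is a reduced homeomorphism $g$ from $B_r$ onto an open subset of
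$Z_R$, then $r\leq R$.
\end{Theorem}

\subsection{Proof of Theorem \ref{thm:nonsqueezing}}
Given $0<\mu<\pi r^2$, choose a smooth function
$\ell\colon[0,\pi r^2]\to[0,\mu]$ which equals $\mu$ near $0$, vanishes
near $\pi r^2$, and satisfies $-1<\ell'<0$ wherever $0<\ell<\mu$. The
function $F(z)=\ell(\pi|z|^2)$ has no critical values in $(0,\mu)$, and
its non-constant orbits have periods $1/|\ell'|>1$. By Theorem
\ref{thm:spectral} and Lemma \ref{lem:squeeze},
$$
\mu=c(F\circ g^{-1})\leq\pi R^2 .
$$
It remains to let $\mu\to\pi r^2$. \qed

\subsection{Proof of Theorem \ref{thm:spectral}}
\label{sec:proof-spectral}
Set $G=F\circ g^{-1}$ and $f^s=g\circ\varphi_F^s\circ g^{-1}$, extended to
$\R^{2m}$ as before, and let $\mu=\max F$. We may assume that $\mu>0$. The
hypotheses on $F$ imply that
\begin{equation}
\label{eq:fixed}
0<t<1\ \text{ and }\ f^t(z)=z\ \Longrightarrow\ G(z)\in\{0,\mu\}.
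\end{equation}
By (V2), $c(G)\leq\mu$. Thus it is enough to show that $c(tG)\geq t\mu$
for $0<t<1$.

\subsubsection{A sheaf on the plane}
We first assemble the filtered homology of all the Hamiltonians $tG$ into
a single complex of sheaves in the variables $(t,a)$.

Choose smooth functions $H_j\to G$ with $0\leq H_j\leq\mu+1$, supported in
a fixed compact set near which the cut-off function $\chi$ equals one. Let
$S^1=\R/8\Z$, let $(t,\sigma)$ be the coordinates on $T^*S^1$, and fix a
smooth function $\beta$ on $S^1$ with $\beta(t)=t$ for $|t|\leq 2$. Put
$L=2(\mu+1)\max|\beta'|$, and let $\kappa(\sigma)$ be a cut-off function
equal to one near $[-L,L]$. On $T^*N$, where $N=S^{2m}\times S^1$,
consider the functions
$$
\mathbf G=\beta(t)\kappa(\sigma)\chi(z')G(z)
\quad\text{and}\quad
\mathbf H_j=\beta(t)\kappa(\sigma)\chi(z')H_j(z).
$$
Set $\Kk=\Psi^1_{\mathbf G}\Oo_N$ and $\Kk_j=\Psi^1_{\mathbf H_j}\Oo_N$.
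Let $\Ff\in\Tt(S^1)$ be the direct image of $\Kk$ under the projection
$N\to S^1$. On the strip $\{|t|<2\}\subset S^1\times\R$ we also use the
coordinates
$$
u=a,\qquad v=a-\mu t .
$$

\begin{Lemma}
\label{lem:plane}
~
\begin{enumerate}
\item[(i)] For $0\leq t\leq 1$, the restriction $\Ff|_t$ is a limit of the
sequence $\Ee_{tH_j}$. In particular, $c(\Ff|_t)=c(tG)$.
\item[(ii)] Over $\{|t|<2\}$, every covector in $\MS(\Ff)$ has the form
$\lambda_1\,du+\lambda_2\,dv$ with $\lambda_1,\lambda_2\geq 0$. Over
$\{0<t<1\}$, we have in addition $\lambda_1\lambda_2=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $|s|<2$, the trajectories of $\mathbf H_j$ issuing from the zero
section remain in $\{|\sigma|\leq L\}$, where $\kappa=1$. By (T2), every
non-zero covector in the microsupport of the solution for $\mathbf H_j$
with initial value $\Oo_N$ has $\tau>0$. So a hypersurface
$\{t=\mathrm{const}\}$ is non-characteristic, and the restriction of the
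solution to it is the solution for $\beta(t)\chi(z')H_j(z)$ with initial
value $\Oo_{S^{2m}}$. Restrictions and direct images do not increase $d$,
and (i) follows by proper base change.

The same description shows that the $dt$-component of a covector in
$\MS(\Kk_j)$ is at most $L\tau$ in absolute value. By (T1), this is also
true for $\Kk$, and hence for its proper direct image $\Ff$. Thus
$\MS(\Ff)$ contains no non-zero covectors with $\tau=0$.

To treat the covectors with $\tau>0$, we apply Proposition
\ref{prop:propagation} to the reduced homeomorphism $g\times\id$ defined
on $X\times\overline{\R^{2m}}\times T^*S^1$ and to the smooth function
$\beta(t)\kappa(\sigma)\chi(z')F$. It shows that $\RS(\Kk)$ is contained
in the set of points
$$
\big(f^{\beta(t)}(z),\,z,\,t,\,-\beta'(t)G(z)\big),
\qquad z\in\R^{2m},\ t\in S^1,
$$
together with the part of the zero section lying over
$\{\infty\}\times S^1$. A covector in $\MS(\Ff)$ comes from a covector in
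$\MS(\Kk)$ whose $S^{2m}$-component vanishes. Over $\{|t|<2\}$, it
therefore has the form
$$
\tau(da-\gamma\,dt)
=\tau\Big(\big(1-\tfrac{\gamma}{\mu}\big)du+\tfrac{\gamma}{\mu}\,dv\Big),
$$
where either $\gamma=0$ or $\gamma=G(z)$ for a fixed point $z$ of $f^t$.
Since $0\leq G\leq\mu$, assertion (ii) follows from \eqref{eq:fixed}.
\end{proof}

Order the points of the strip by declaring that $(u,v)\leq(u',v')$ when
$u\leq u'$ and $v\leq v'$.

\begin{Lemma}
\label{lem:convex}
Let $K\subset\{|t|<2\}$ be a compact convex set with a greatest element
$y$. Then the restriction $H^*(K;\Ff)\to H^*(\Ff_y)$ is an isomorphism.
\end{Lemma}

\begin{proof}
Project $K\smallsetminus\{y\}$ to the circle of directions at $y$. The
non-empty fibers are segments $[y',y)$ with $y'\leq y$. All covectors in
Lemma \ref{lem:plane}(ii) are non-negative on $y-y'$. Hence the
restriction of $\Ff$ to the line through $y'$ and $y$, oriented from $y'$
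to $y$, has non-negative microsupport, \cite[Corollary 6.4.4]{ks}. By
\eqref{eq:morse}, the compactly supported cohomology of every fiber
vanishes. Therefore $H^*_c(K\smallsetminus\{y\};\Ff)=0$.
\end{proof}

Let $\Pi=\{0\leq t\leq 1,\ 0\leq a\leq\mu\}$. For $(u,v)\in\Pi$ set
$$
K(u,v)=\{y\in\Pi\mid y\leq(u,v)\}
\quad\text{and}\quad
P(u,v)=H^*(K(u,v);\Ff).
$$
By Lemma \ref{lem:convex}, $P(u,v)$ is the cohomology of the stalk of
$\Ff$ at $(u,v)$, and the restriction $P(u+\rho,v+\rho)\to P(u,v)$ is a
structure map of $\Ff|_t$. For an interval $I=(u_1,u_2]$ we also define
$$
Q(I,v)=H^*\big(K(u_2,v),K(u_1,v);\Ff\big).
$$
All maps between these groups below are restrictions or connecting
homomorphisms.

Finally, put $\HH=H^*([0,1]\times\R;\Ff)$. By (T3), $\Ff$ is at a finite
distance from the direct image of $\Oo_N$. Interleavings induce
isomorphisms on global cohomology, compatibly with restriction in $t$.
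Hence $\HH\cong H^*(S^{2m})$, and the restriction
$\HH\to H^*(\R;\Ff|_t)$ is an isomorphism for every $t\in[0,1]$. We call
the classes in the image of $\HH\to P(u,v)$ \emph{global}. Let $e$ be the
non-zero element of $\HH^{2m}$. By Lemma \ref{lem:plane}(i), at the point
of $\Pi$ with coordinates $(t,a)$,
\begin{equation}
\label{eq:e}
e\neq 0\ \text{ in $P$ if }a>c(tG),\qquad
e=0\ \text{ in $P$ if }a<c(tG).
\end{equation}

\subsubsection{Outline of the proof}
The theorem follows from two claims. The first one expresses the absence
of periodic orbits in the shell $\{0<F<\mu\}$: the groups $Q$ do not
change when the height of the Hamiltonian is varied.

\begin{Claim}
\label{claim1}
Let $I=(u_1,u_2]$ and $v_1<v_2$. If the rectangle
$[u_1,u_2]\times[v_1,v_2]$ lies in $\Pi\cap\{0<t<1\}$, then
$Q(I,v_2)\to Q(I,v_1)$ is an isomorphism.
\end{Claim}

The second one says that, for small $t$, no class which is born at a
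definite positive action can persist for an amount of action comparable to
$t$.

\begin{Claim}
\label{claim2}
Let $0<u_*<\mu$. For $\rho>0$, set $I=(u_*-3\rho,u_*+\rho]$ and
$v=u_*-4\rho$. If $\rho$ is small enough, then the map
$Q(I+2\rho,v+2\rho)\to Q(I,v)$ is zero.
\end{Claim}

Let us assume the claims and suppose that $c(t_0G)<t_0\mu$ for some
$t_0\in(0,1)$. Choose $a_0$ with $c(t_0G)<a_0<t_0\mu$, and put
$v_0=a_0-t_0\mu<0$. The points $(u,v_0)$ with $0\leq u\leq v_0+\mu$ lie in
$\Pi$, and at all of them $t\geq t_1=-v_0/\mu>0$. By (V2) and Lemma
\ref{lem:squeeze}, $c(tG)\geq c(t_1G)>0$ at these points. Hence, by
\eqref{eq:e}, the class $e$ vanishes in $P(u,v_0)$ for small $u>0$, and it
does not vanish for $u=a_0$. So there is a number $u_*$ with
$$
0<u_*\leq a_0<v_0+\mu
$$
such that $e=0$ in $P(u,v_0)$ for $u<u_*$ and $e\neq 0$ in $P(u,v_0)$ for
$u>u_*$.

Take $\rho$, $I$ and $v$ as in Claim \ref{claim2}, with $\rho$ so small
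that $4\rho<u_*$ and $u_*+3\rho<v_0+\mu$. Consider the commutative diagram
$$
\begin{CD}
Q(I+2\rho,v+2\rho) @>>> Q(I,v)\\
@VVV @VVV\\
Q(I+2\rho,v_0) @>>> Q(I,v_0).
\end{CD}
$$
On the rectangles $(\bar I+2\rho)\times[v_0,v+2\rho]$ and
$\bar I\times[v_0,v]$ we have $\rho\leq\mu t<\mu$. Thus the vertical
arrows are isomorphisms by Claim \ref{claim1}. The top arrow is zero by
Claim \ref{claim2}, and hence so is the bottom one.

On the other hand, $e$ vanishes in $P(u_*-\rho,v_0)$. Therefore its image
in $P(u_*+3\rho,v_0)$ comes from a class in $Q(I+2\rho,v_0)$. The image of
that class in $Q(I,v_0)$ is non-zero, because it maps to $e\neq 0$ in
$P(u_*+\rho,v_0)$. This contradiction proves the theorem.

\subsubsection{Proof of Claim \ref{claim1}}
We have
$$
K(u_1,v_2)\cap K(u_2,v_1)=K(u_1,v_1),
$$
and the complement of $K(u_1,v_2)\cup K(u_2,v_1)$ in $K(u_2,v_2)$ is
$A=(u_1,u_2]\times(v_1,v_2]$. By excision and the exact sequence of a
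triple, it suffices to show that $H^*_c(A;\Ff)=0$.

Let $\Gg$ be the restriction of $\Ff$ to $A$, extended by zero to the open
quadrant $\Omega=\{u>u_1,\ v>v_1\}$. Near $A$ it is the tensor product of
$\Ff$ and $\F_{\{u\leq u_2,\,v\leq v_2\}}$. By Lemma \ref{lem:plane}(ii),
the microsupport of the first factor consists of non-negative multiples of
$du$ or of $dv$. The covectors in the microsupport of the second factor
have both components non-positive. The sum of these two constant cones is
a closed set which misses the open positive quadrant. By
\cite[Corollary 6.4.5]{ks}, $\MS(\Gg)$ contains no covector
$\lambda_1\,du+\lambda_2\,dv$ with $\lambda_1>0$ and $\lambda_2>0$.

The function $\phi=(u-u_1)(v-v_1)\colon\Omega\to(0,\infty)$ is proper on
$A$, and both components of $d\phi$ are positive. Consequently the complex
$\Ee=R\phi_!\Gg$ on $(0,\infty)$ satisfies
$\MS(\Ee)\subset\{\tau\leq 0\}$. It vanishes outside $(0,l]$, where
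$l=\max_A\phi$. By \eqref{eq:morse},
$$
H^*_c(A;\Ff)=H^*_c((0,l];\Ee)
=\varinjlim_{\eps\to 0}H^*_c((\eps,l];\Ee)=0 .
$$
\qed

\subsubsection{Proof of Claim \ref{claim2}}
Fix one of the approximations $H=H_j$ with $\sup|H-G|<\mu/(10\,C_0)$. By
Lemma \ref{lem:plane}(i) and (T3),
\begin{equation}
\label{eq:close}
d(\Ff|_t,\Ee_{tH})\leq C_0\,t\sup|H-G|<\rho/2
\quad\text{for }0<t\leq 5\rho/\mu .
\end{equation}
Since $H$ is smooth and compactly supported, the periods of its
non-constant orbits are bounded away from zero; see, e.g., \cite{hz}. So,
when $\rho$ is small and $t\leq 5\rho/\mu$, all one-periodic orbits of
$tH$ are constant and have actions at most $t(\mu+1)<u_*/2$. By (V1),
\begin{equation}
\label{eq:stable}
H^*(\R;\Ee_{tH})\to H^*((\Ee_{tH})_a)
\quad\text{is an isomorphism for }a\geq u_*/2 .
\end{equation}

Assume also that $8\rho<u_*$ and $u_*+4\rho<\mu$. Let $y=(u',v')$ be a
point of $\Pi$ with $0<t\leq 5\rho/\mu$ and $|u'-u_*|\leq 3\rho$. A
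$\rho/2$-interleaving, which exists by \eqref{eq:close}, gives two facts.
\begin{enumerate}
\item[(a)] \emph{The map $\HH\to P(y)$ is injective.} Indeed, by
\eqref{eq:stable}, its composition with
$P(y)\to H^*((\Ee_{tH})_{u'-\rho/2})$ is an isomorphism.
\item[(b)] \emph{The image of $P(u'+\rho,v'+\rho)\to P(y)$ consists of
global classes.} Indeed, this map factors through
$H^*((\Ee_{tH})_{u'+\rho/2})$. By \eqref{eq:stable}, every class in that
group extends to $\R$, and a morphism of complexes of sheaves preserves
this property.
\end{enumerate}

Write $I=(u_1,u_2]$. For $i=0,1,2$, the points $(u_1+i\rho,v+i\rho)$ lie
over $t=\rho/\mu$, and the points $(u_2+i\rho,v+i\rho)$ lie over
$t=5\rho/\mu$. Thus (a) and (b) apply to them. We use the exact sequences
\begin{multline*}
P(u_2+i\rho,v+i\rho)\to P(u_1+i\rho,v+i\rho)
\stackrel{\delta}{\to}Q(I+i\rho,v+i\rho)\\
\to P(u_2+i\rho,v+i\rho)\to P(u_1+i\rho,v+i\rho).
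\end{multline*}

Let $\zeta\in Q(I+2\rho,v+2\rho)$, and let $\zeta'$ be its image in
$Q(I+\rho,v+\rho)$. By (b), the image of $\zeta'$ in $P(u_2+\rho,v+\rho)$
is the restriction of a class in $\HH$. By exactness, this class vanishes
in $P(u_1+\rho,v+\rho)$, so it is zero by (a). Hence $\zeta'=\delta\eta$
for some $\eta\in P(u_1+\rho,v+\rho)$. Using (b) again, we see that the
image of $\eta$ in $P(u_1,v)$ is global. It therefore comes from
$P(u_2,v)$ and is annihilated by $\delta$. Thus $\zeta$ maps to zero in
$Q(I,v)$.

Claim \ref{claim2} is proved, and with it Theorem \ref{thm:spectral}. \qed

\section{A capacity preserved by reductions}
\label{sec:capacity}

Theorem \ref{thm:nonsqueezing} allows us to imitate the definition of the
Gromov width. For a symplectic manifold $(X,\omega)$ of dimension $2m$,
let $w(X,\omega)$ be the supremum of $\pi r^2$ over all reduced
homeomorphisms from $B_r$ onto open subsets of $X$.

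\begin{Theorem}
\label{thm:w}
~
\begin{enumerate}
\item {\rm [Invariance].} If there is a reduced homeomorphism $X\to X'$,
then $w(X)=w(X')$.
\item {\rm [Monotonicity].} If $Y\subset X$ is open, then
$w(Y)\leq w(X)$.
\item {\rm [Homogeneity].} For $\lambda>0$, we have
$w(X,\lambda\omega)=\lambda\,w(X,\omega)$.
\item {\rm [Normalization].} We have $w(B_r)=w(Z_r)=\pi r^2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Invariance and monotonicity follow from Lemma \ref{lem:pseudogroup}. A
reduced homeomorphism remains reduced when both symplectic forms are
multiplied by $\lambda$, as one sees by conjugating its lifts with
$p\mapsto\lambda p$. This gives homogeneity. Normalization follows from
Theorem \ref{thm:nonsqueezing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:capacity}]
We prove all three assertions for an arbitrary reduced homeomorphism $g$.
Assertion (i) is contained in Theorem \ref{thm:w}.

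A diffeomorphism which preserves a normalized capacity of all open sets is
symplectic or anti-symplectic at each point, \cite[Section 2.2]{hz}. If
$g$ is a diffeomorphism, this applies to $g\times\id_{\R^2}$, which cannot
be anti-symplectic. This proves (ii).

Now let $m=1$. By Moser's argument, a relatively compact open disc in a
surface is symplectomorphic to a round disc of the same area, and so its
capacity $w$ equals its area. Hence $g$ preserves the area of small discs,
and therefore the measure. Recall that a homeomorphism between surfaces
which preserves both area and orientation is symplectic, \cite{oh,si}.
Suppose that $g$ reverses orientation near some point, and let $\varrho$
be a reflection in a Darboux chart at the image of this point. Then
$\varrho\circ g$ is locally a symplectic homeomorphism. By Lemma
\ref{lem:pseudogroup}, the diffeomorphism
$\varrho=(\varrho\circ g)\circ g^{-1}$ is reduced, contrary to (ii). Thus
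$g$ preserves orientation, and (iii) follows.
\end{proof}

Since being reduced is a local property which is stable under composition
with symplectic homeomorphisms, the definition of $w$ also makes sense for
the topological symplectic manifolds studied in \cite{cz}. Theorem
\ref{thm:w} thus equips these manifolds with a normalized capacity.

Our argument does not decide whether a reduction is a symplectic
homeomorphism when $m\geq 2$, nor whether $w$ coincides with the Gromov
width.

\end{document}
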